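\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\cP}{\mathcal P}\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\fn}{\mathfrak n}\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\epsilon}\newcommand{\bl}{\mathbf l}
\DeclareMathOperator{\acl}{acl}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}

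\begin{document}
\title{Escape of mass and approximate subgroups of class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
David and Shapira constructed compact orbits of the diagonal group whose mass lies at a height
which is a power of the discriminant $D$. Their orders have very small regulators. We prove that
this is forced for maximal orders of fields without intermediate subfields. If the regulator is at
least $D^\eps$, the orbit gives mass at most $D^{-\kappa}$ to the cusp above height $D^\eps$, and
to every tube of radius $D^{-\eps}$. The same holds for the Heegner points in a coset of any
subgroup of size $D^\eps$ of a class group. Here $\eps>0$ is arbitrary, whereas the approach
through $L$-functions stops at size $D^{1/4}$ even under GRH. Both results follow from a theorem
of sum-product type for Arakelov class groups.
\end{abstract}
\maketitle

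\section{Introduction}
Let $A$ be the positive diagonal group, acting on $X=\SL_n(\R)/\SL_n(\Z)$. An ideal in a totally
real field of degree $n$ gives a compact $A$-orbit, and such an orbit can be very badly
distributed. This paper asks which orbits can be.

Throughout, $K$ is a number field of degree $n\ge2$, $D$ is the absolute value of its
discriminant, and $R_K$ is its regulator. We call $K$ \emph{primitive} if its only subfields are
$\Q$ and $K$. This is automatic when $n$ is prime.

\subsection{Escape of mass}
The \emph{height} $\hgt(L)$ of a unimodular lattice is the inverse length of its shortest nonzero
vector. David and Shapira \cite{DS} produced families of cubic orders, infinitely many of them
maximal, whose orbits exhibit partial or full escape of mass. In their examples the escaping mass
lies at height $D^c$ with $c>0$, and the regulator is $O(\log^2D)$. Einsiedler, Lindenstrauss,
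Michel and Venkatesh \cite{ELMV} had conjectured that small volume is the only source of bad
behaviour, in the sense that orbits of volume at least $D^\eps$ have algebraic limits.

Our first result is a converse to the construction of \cite{DS}. For a lattice $z$, let the
\emph{tube} $\cT(z,r)$ consist of the lattices $ahz$, where $\|h-1\|\le r$ and $a$ is diagonal with
entries of absolute value in $[e^{-1},e]$.

\begin{theorem}\label{thm:orbits}
For every $n\ge2$ and $\eps>0$ there is $\kappa>0$ with the following property. Let $K$ be a
primitive totally real field of degree $n$ with $D\ge1/\kappa$ and $R_K\ge D^\eps$. Let $\mu$ be
the invariant probability measure on the $A$-orbit of any fractional ideal of $\cO_K$. Then
\begin{enumerate}
\item $\mu(\{L:\hgt(L)\ge D^\eps\})\le D^{-\kappa}$;
\item $\mu(\cT(z,D^{-\eps}))\le D^{-\kappa}$ for every $z\in X$.
\end{enumerate}
\end{theorem}

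Thus any sequence of maximal cubic orders which loses mass in the manner of \cite{DS} has
$R_K=D^{o(1)}$.

\subsection{Subgroups of class groups}
The proof does not use the dynamics of $A$, and it applies in every signature. For imaginary
quadratic fields it bears on the sparse equidistribution problem of Michel and Venkatesh \cite{MV}.

\begin{theorem}\label{thm:CM}
For every $\eps>0$ there is $\kappa>0$ with the following property. Let $K$ be imaginary quadratic
with $D\ge1/\kappa$. Let $C$ be a coset of a subgroup of its class group, with $|C|\ge D^\eps$.
Then
\begin{enumerate}
\item at most $D^{-\kappa}|C|$ classes in $C$ contain an integral ideal of norm at most
$D^{1/2-\eps}$;
\item a ball of radius $D^{-\eps}$ in the modular surface contains at most $D^{-\kappa}|C|$ of the
Heegner points of $C$.
\end{enumerate}
\end{theorem}

In particular, the exponent in Minkowski's bound is sharp for almost all elements of every such
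coset.

\subsection{Structure of the paper and results}
Give $K_\R=K\otimes\R$ the norm $|v|^2=\sum_\sigma|\sigma v|^2$, summed over the $n$ embeddings.
Let $\cP$ be the set of lattices $a\fa\subset K_\R$, where $\fa$ is a fractional ideal,
$a\in K_\R^\times$ and $|\Nm a|\Nm\fa=1$. Multiplication of lattices makes $\cP$ a compact abelian
group, the oriented Arakelov class group. We write it additively. The lattice $L_x=D^{-1/2n}x$ is
unimodular for $x\in\cP$. When $K$ is totally real, the connected components of $\cP$ are the
compact $A$-orbits with order $\cO_K$. A \emph{cell} is a subset of the form
$\{ax\in\cP: e^{-1}\le|\sigma a|\le e\text{ for all }\sigma\}$, with $x\in\cP$.

\begin{definition}\label{def:unstable}
Let $g\in\GL_m(K_\R)$ and $x\in\cP$, and let $\ell_1\le\dots\le\ell_{nm}$ be the successive minima
of the $\Z$-lattice $gx^{\oplus m}$. We call $x$ \emph{$(g,\eps)$-unstable} if there is $r$ such
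that $\ell_{r+1}\ge D^\eps\ell_r$ and the $\Q$-span of the vectors of length at most $\ell_r$ is
not a $K$-subspace.
\end{definition}

The main case is $m=1$, $g=1$, where this says that $L_x$ has height a power of $D$. The case $m=2$
will detect tubes. Our main theorem says that the unstable points contain no approximate subgroups,
apart from those which lie in few cells.

\begin{theorem}\label{thm:main}
For every $n\ge2$, $m\ge1$ and $\eps>0$ there is $\kappa>0$ with the following property. Let $K$ be
primitive of degree $n$ with $D\ge1/\kappa$, and let $g\in\GL_m(K_\R)$ satisfy $\|g^{\pm1}\|\le D$.
Let $\cA\subset\cP$ be a set of at most $D^{2n}$ points, all $(g,\eps)$-unstable, such that no cell
contains more than $D^{-\eps}|\cA|$ of them. Then
\[
|\{(x_1,x_2,x_3,x_4)\in\cA^4:x_1+x_2=x_3+x_4\}|\le D^{-\kappa}|\cA|^3 .
\]
\end{theorem}

We argue by contradiction in an ultraproduct, which is set up in \S\ref{sec:prelim}. The central
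step is in \S\ref{sec:tensor}. A certain projection of the tensor product of the lattices
$x+h_1,\dots,x+h_s$ does not depend on $x$. We deduce that the short subspaces of all unstable
translates of $x$ generate a field of bounded transcendence degree. In \S\ref{sec:group} this field
is shown to come from a commutative algebraic group. In \S\ref{sec:end} we determine the group and
reach a contradiction, using two counting lemmas from \S\ref{sec:count}.
Theorems~\ref{thm:orbits} and~\ref{thm:CM} are deduced in \S\ref{sec:cor}.

We do not prove equidistribution, and we do not exclude escape of mass at heights $D^{o(1)}$. The
proof gives no explicit $\kappa$. It also uses maximality of the order, so it leaves open the
problem of \cite{DS} about orders in a fixed field.

\begin{problem}
Do the measures in Theorem~\ref{thm:orbits} form a tight family for fixed $n$ and $\eps$?
\end{problem}

\subsection{Comparison with earlier results}
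The density conjecture for shapes of unit lattices in \cite{DS} was proved by Dang, Gargava and Li
\cite{DGL1,DGL2}. Other badly distributed orbits were constructed in \cite{ELMV,Sh,SY}.

Equidistribution of the whole group $\cP$ is due to Duke \cite{Du} for $n=2$ and to \cite{ELMV3} for
$n=3$. See \cite{OAI} for totally real fields of larger prime degree. For $n=2$, subconvexity gives
equidistribution of subgroups whose index is a small power of $D$ \cite{HM,HY}, and GRH gives it
for volume $D^{1/4+\eps}$ (see the discussion in \cite[\S1]{ELMV}). Counting ideals gives the bound
for the cusp above height $D^\eta$ only when the volume exceeds $D^{1/2-n\eta}$. For volume
$D^\eps$, \cite{ELMV} shows that a limiting probability measure has positive entropy, which
controls a small proportion of the mass. We know of no earlier bound for almost all of the mass in
that range. The condition $R_K\ge D^\eps$ is expected to be typical, but it is not known to hold
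infinitely often in a fixed degree. Theorem~\ref{thm:main} has no such condition.

The model for these questions, as stressed in \cite{ELMV}, is the theorem of Bourgain, Glibichuk
and Konyagin \cite{BGK} on subgroups of $\F_p^\times$ of size $p^\eps$. Its proof uses the addition
in $\F_p$, which has no counterpart in a class group. Our use of tensor powers and the law of large
numbers is inspired by the proofs of the subspace theorem, in particular \cite{FW}. The combination
of coarse dimension and group configurations comes from the work of Hrushovski \cite{Hr} and
Bays--Breuillard \cite{BB} on Elekes--Szab\'o problems. The iteration of the determinant method in
Lemma~\ref{lem:abelian} follows Ellenberg, Lawrence and Venkatesh \cite{ELV}.

\section{Preliminaries}\label{sec:prelim}
Suppose that Theorem~\ref{thm:main} fails for some $n,m,\eps$. Take counterexamples for
$\kappa=1,\frac12,\frac13,\dots$ and form their ultraproduct $(K,D,g,\cA)$, inside a nonprincipal
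ultrapower of $(V_{\omega+\omega},\in)$. This structure is $\aleph_1$-saturated, and we work in it
until the end of \S\ref{sec:end}.

A quantity is $O(1)$ if it is bounded by a standard real, and $o(1)$ if it is infinitesimal.
Arithmetic notions (rational numbers, ideals, degrees, heights, Galois conjugates) are internal.
Algebraic closures and transcendence degrees of subfields have their ordinary meaning. We rescale
$g$ by a positive scalar so that the lattices $gx^{\oplus m}$ are unimodular. Then
$\|g^{\pm1}\|\le D^3$.

A \emph{base} is a countable set $M$ of parameters containing $K$, its embeddings, $g$, $\cA$ and
the choice functions used below. We write $Mb$ for $M\cup\{b\}$. For an internal set $Y$ let
$\delta(Y)$ be the standard part of $\log|Y|/\log D$. The \emph{coarse dimension} of an element is
\[
\delta(a/M)=\inf\{\delta(Y):a\in Y,\ Y\text{ definable over }M\}.
\]
We use the following standard facts \cite{Hr}, \cite[\S2]{BB}.
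\begin{itemize}
\item $\delta(a,b/M)=\delta(a/Mb)+\delta(b/M)$, and $\delta(a/Mb)$ depends only on the type of
$(a,b)$ over $M$.
\item A decreasing intersection of nonempty $M$-definable sets $Y_j$ contains an element $a$ with
$\delta(a/M)=\inf\delta(Y_j)$.
\end{itemize}
Elements of finite dimension are \emph{$\delta$-independent} over $M$ if their joint dimension is
the sum of their dimensions. Adding elements of dimension zero to $M$ changes no dimension, and we
do so freely.

Put $\rho=\delta(\cA)$. By the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa
inequalities \cite{TV}, we may replace $\cA$ by a subset of density $D^{-o(1)}$ for which all sets
$\cA\pm\dots\pm\cA$ have dimension $\rho$. The intersection of $\cA$ with any cell has dimension at
most $\rho-\eps$.

\begin{lemma}\label{lem:cubes}
In an $M$-definable abelian group the following hold.
\begin{enumerate}
\item Suppose that $a_1+a_2=a_3$, with the $a_i$ pairwise $\delta$-independent over $M$. Then there
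is an internal set $Y$ of realizations of the type of $a_1$ over $M$ such that $Y$ and all
$Y\pm\dots\pm Y$ have dimension $\delta(a_1/M)$.
\item Suppose that $Y$ is $M$-definable, $y\in Y$, and $\delta(y/M)=\delta(Y-Y)=r$. Then for every
$k$ there are $\delta$-independent $y_0,h_1,\dots,h_k$ of dimension $r$ over $M$ such that all
points $y_0+\sum_{i\in I}h_i$, $I\subset\{1,\dots,k\}$, have the type of $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Any two of the $a_i$ determine the third, so all have the same dimension $r$. Any $M$-definable
sets $Y_i\ni a_i$ contain $D^{2r-o(1)}$ solutions of $b_1+b_2=b_3$. By saturation there are
internal sets $Y_i$ with this property which consist of realizations of the three types and have
size at most $D^{r+o(1)}$. Apply the two theorems just quoted.

(2) Induction on $k$ with H\"older's inequality shows that a set $Y'\subset Y$ contains at least
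$|Y'|^{2^k}/|Y-Y|^{2^k-k-1}$ such cubes. For $M$-definable $Y'\ni y$ this is $D^{(k+1)r-o(1)}$. So
there is a cube of dimension $(k+1)r$ inside the type of $y$. Each of $y_0,h_i$ has dimension at
most $r$, and the claim follows.
\end{proof}

Let $\F$ be the set of internal algebraic numbers of degree $O(1)$ and logarithmic Weil height
$O(\log D)$. Its elements have finite dimension. Put
\[
\F_M=\{z\in\F:\delta(z/M)=0\}.
\]
Both are algebraically closed fields. Fix an algebraically closed field $\Omega$ of infinite
transcendence degree over the internal algebraic numbers. We write $\acl(\cdots)$ for the algebraic
closure in $\Omega$ of the field generated by the indicated fields and coordinates. Independence of
fields means algebraic independence.

\begin{lemma}\label{lem:indep}
If $a,b$ are $\delta$-independent over $M$, then $\F_{Ma}$ and $\F_{Mb}$ are linearly disjoint, and
hence independent, over $\F_M$.
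\end{lemma}
\begin{proof}
Let $z$ be a vector over $\F_{Ma}$ lying in a hyperplane defined over $\F_{Mb}$. Among the
subspaces $Z\ni z$ defined over $\F$ which are $\delta$-independent of $z$ over $M$, choose one of
least linear dimension. It is a proper subspace. Let $Z'$ have the type of $Z$ over $Mz$ and be
$\delta$-independent of $Z$ over $Mz$. Then $\delta(Z,Z'/Mz)=2\delta(Z/M)$, so the pair $(Z,Z')$ is
$\delta$-independent of $z$. Minimality, applied to $Z\cap Z'$, gives $Z=Z'$. Hence
$\delta(Z/M)=\delta(Z'/MzZ)=0$, and $Z$ is defined over $\F_M$.
\end{proof}

For $x\in\cP$ choose a shortest nonzero vector $a_x\in x$, with $a_0=1$, and put
$\fa_x=a_x^{-1}x$. We have $|a_x|\ll D^{1/2n}$ and $|\Nm a_x|\ge1$. So
$\log|\sigma a_x|=O(\log D)$ for all $\sigma$, and $\fa_x^{-1}$ is integral of norm $O(\sqrt D)$.
It follows that
\[
c(x,y)=a_xa_y/a_{x+y}\in K^\times,
\]
which generates $\fa_{x+y}/\fa_x\fa_y$, has height $O(\log D)$.

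Call $y\in\cP$ \emph{localized} over $M$ if $y=a\fc$, where $\delta(\fc/M)=0$ and
$\log|\sigma a|=O(\log D)$ for all $\sigma$. The localized points form a subgroup.

\begin{lemma}\label{lem:loc}
A point $y$ is localized over $M$ if and only if $\delta(\fa_y/M)=0$. A point $y\in\cA$ with
$\delta(y/M)=\rho$ is not localized over $M$.
\end{lemma}
\begin{proof}
Let $y=a\fc$ be localized. The integer parts of the numbers $\log|\sigma a|$ have dimension zero.
Together with $\fc$ they confine $y$ to a cell, which proves the second assertion. They also
determine the norm $v\mapsto|av|$ up to a bounded factor. This leaves $O(1)$ candidates for a
shortest vector of $\fc$, and hence for $\fa_y$. The converse is clear.
\end{proof}

Finally, we quote two theorems. The first is Hrushovski's abelian group configuration theorem; see
\cite[Theorem C.2]{BHM} and \cite[Theorem 3.3]{BB}.

\begin{theorem}\label{thm:config}
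Let $k\subset L_I\subset\Omega$, for $\emptyset\ne I\subset\{1,2,3\}$, be algebraically closed
fields, of finite transcendence degree over $k$. Suppose that $L_1,L_2,L_3$ are independent over
$k$. Suppose also that for disjoint $I,I'$, any two of $L_I,L_{I'},L_{I\cup I'}$ are independent
over $k$ and the third is algebraic over them. Then there are a connected commutative algebraic
group $G$ over $k$ and generic points $\xi_1,\xi_2$ of $G$ with
\[
L_1=\acl(k,\xi_1),\qquad L_2=\acl(k,\xi_2),\qquad L_{\{1,2\}}=\acl(k,\xi_1+\xi_2).
\]
\end{theorem}

The usual statement also asks that all other triples be independent. This is automatic in
characteristic zero. Indeed, the hypotheses identify the space of differentials of $L_I$ over $k$
with $Z\otimes\mathbf 1_I\subset Z\otimes\Omega^3$ for a single vector space $Z$, and the other
triples of vectors $\mathbf 1_I$ are linearly independent.

\begin{theorem}[Broberg \cite{Br}; see also \cite{ELV}]\label{thm:broberg}
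Let $Y\subset\mathbb P^l$ be an irreducible variety over $\Q$ of dimension $r\ge1$ and degree $d$,
and let $\eta>0$. The rational points of $Y$ of multiplicative height at most $H$ lie on
$O_{l,d,\eta}(H^{(r+1)/d^{1/r}+\eta})$ hypersurfaces of degree $O_{l,d,\eta}(1)$, none of which
contains $Y$.
\end{theorem}

\section{Approximate groups of unstable lattices}
\subsection{Ideals and abelian varieties}\label{sec:count}
We begin with two kinds of groups which have no large approximate subgroups of height $O(\log D)$.

\begin{lemma}\label{lem:ideals}
Let $\fb_1\fb_2=\fb_3$ be fractional ideals in an $M$-definable number field of degree $O(1)$, each
a quotient of integral ideals of norm $D^{O(1)}$. If they are pairwise $\delta$-independent over
$M$, then $\delta(\fb_1/M)=0$.
\end{lemma}
\begin{proof}
Let $\fr_i$ be the product of the primes occurring in $\fb_i$. By the divisor bound,
$\gcd(\fr_1,\fr_2)$ has dimension zero over $M\fb_1$ and over $M\fb_2$. By independence it has
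dimension zero over $M$. The same holds for $\gcd(\fr_1,\fr_3)$, and so for the least common
multiple of these two ideals, which is $\fr_1$. By Rankin's trick, only $D^{o(1)}$ integral ideals
of norm $D^{O(1)}$ are composed of primes dividing $\fr_1$.
\end{proof}

\begin{lemma}\label{lem:abelian}
Let $B$ be an abelian variety over $\F_M$. If $P_1+P_2=P_3$ in $B(\F)$, and the $P_i$ are pairwise
$\delta$-independent over $M$, then $\delta(P_1/M)=0$.
\end{lemma}
\begin{proof}
Embed $B$ by a symmetric very ample line bundle $\mathcal L$, and add the parameters of $B$ to $M$.
By spreading out, $B$ is the fibre of a standard abelian scheme at a point of height $O(\log D)$.
The Weil height on $B$ and the canonical height $\hat h$ therefore differ by $O(\log D)$, uniformly
on $B$, by the theorem of Silverman and Tate \cite[Theorem A]{Si}.

Let $r=\delta(P_1/M)$. By both parts of Lemma~\ref{lem:cubes}, for every $k$ there is a cube whose
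vertices have the type of $P_1$ and whose edges $Q_1,\dots,Q_k$ satisfy $\delta(Q_i/M)\ge r$. The
vertices have $\hat h\le C\log D$ and the edges have degree at most $e$, with $C$ and $e$
independent of $k$. The average of the nonnegative quadratic form $\hat h$ over the vertices is at
least $\frac14\sum\hat h(Q_i)$. Taking $k$ large, we find that for every standard $j$ the set
\[
\Sigma_j=\{Q\in B:\deg Q\le e,\ \hat h(Q)\le j^{-2}\log D\}
\]
has dimension at least $r$. It remains to show that $\delta(\Sigma_j)\to0$.

Embed $B$ again, by $Q\mapsto(Q,jQ)$ followed by the Segre map. This pulls $\cO(1)$ back to
$\mathcal L^{1+j^2}$. The points of $\Sigma_j$ now have Weil height at most $C'\log D$, with $C'$
independent of $j$. Let $Z$ be the union of the Galois conjugates of the image of $B$. For
$e'\le e$, map $Z^{e'}$ to a projective space by regarding points as linear forms and multiplying
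them. This map is finite, has at most $e!$ points in each fibre, and pulls $\cO(1)$ back to
$\cO(1,\dots,1)$. Hence every subvariety of dimension $i\ge1$ of its image has degree at least
$j^{2i}/e!$.

The Galois orbit of a point of degree $e'$ in $\Sigma_j$ gives a rational point of this image, of
logarithmic height at most $eC'\log D+O(1)$, and this rational point determines the orbit. Apply
Theorem~\ref{thm:broberg} to the components of the image, then to the components of the resulting
hypersurface sections, and so on. All degrees stay $O(1)$ by B\'ezout's theorem. After at most
$e\dim B$ steps we reach points. This gives $\delta(\Sigma_j)\le C''/j^2$, with $C''$ independent
of $j$.
\end{proof}

\subsection{Tensor products of translates}\label{sec:tensor}
Put $N=nm$. The embeddings of $K$ identify $K\otimes\Omega$ with $\Omega^n$, and
$V=K^m\otimes\Omega$ with $\Omega^N$. The torus $T=(K\otimes\Omega)^\times/\Omega^\times$ acts on
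the subspaces of $V$.

For $y\in\cA$, let $U_y\subset K^m$ be the $\Q$-subspace such that $ga_yU_y$ is the span in
Definition~\ref{def:unstable}, for the least admissible $r$. We also write $U_y$ for its span in
$V$. The elements of $K$ which preserve $U_y$ form a proper subfield. Since $K$ is primitive,
\begin{equation}\label{eq:stab}
\text{the stabilizer of $U_y$ in $T$ is trivial.}
\end{equation}

The space $U_y$ depends on the choice of $a_y$, and we introduce a coordinate to keep track of
this. A \emph{framed point} is a pair $\tilde x=(x,u)\in\cP\times T$. Framed points form an abelian
group under
\[
(x,u)+(y,v)=(x+y,\ uv/c(x,y)).
\]
For $\tilde y=(y,v)$ with $y\in\cA$, put $U(\tilde y)=vU_y$. Let $E(\tilde x/M)$ be the smallest
algebraically closed field containing $\F_M$ over which all the spaces
\[
U(\tilde x+(h,1)),\qquad h\in\cP\text{ definable over }M,\quad x+h\in\cA,
\]
are defined. We have
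\begin{align}
E(\tilde x+(h,1)/M)&=E(\tilde x/M)\quad\text{for $M$-definable }h,\label{eq:transl}\\
E((x,u)/M)&\subset\acl(\F_{M\fa_x},u).\label{eq:coarse}
\end{align}
The first holds because $c(h,h')$ is defined over $\F_M$ for $M$-definable $h,h'$. For the second,
note that $c(x,h)^{-1}U_{x+h}$ is spanned by the first $r$ minima of $(\fa_x\fa_h)^{\oplus m}$ for
the norm $v\mapsto|ga_xa_hv|$. These vectors have height $O(\log D)$. Because of the gap in the
minima, their span is determined by $h$, $r$, $\fa_x$ and the integer parts of the numbers
$\log|\sigma a_x|$.

\begin{proposition}\label{prop:trdeg}
The transcendence degree of $E(\tilde x/M)$ over $\F_M$ is bounded in terms of $n,m,\eps$.
\end{proposition}
\begin{proof}
Let $s$ be a large standard multiple of $n$. The constants $c_0,C>0$ below depend only on $n,m,\eps$
and may change from line to line. Write $\tilde x=(x,u)$, and lift $u$ to
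$(K\otimes\Omega)^\times$.

We choose $M$-definable points $h_1,h_2,\dots$ with $x+h_j\in\cA$, and fields
$\F_M=k_0\subset k_1\subset\cdots$, as follows. If possible, take $h_j$ such that
$U_j=U(\tilde x+(h_j,1))$ is not defined over $k_{j-1}$. Take
$b_{j,1},\dots,b_{j,N}\in(\fa_x\fa_{h_j})^{\oplus m}$ such that the vectors $ga_xa_{h_j}b_{j,l}$ are
independent and realize the successive minima of $g(x+h_j)^{\oplus m}$. Put
\[
e_{j,l}=ub_{j,l}\in V,\qquad k_j=\acl(k_{j-1},e_{j,1},\dots,e_{j,N}).
\]
If the process stops before step $s$, the transcendence degree is at most $N^2s$. Suppose that it
does not.

Write the minima as $D^{\lambda_{j,l}+o(1)}$, with $\lambda_{j,l}$ standard. There are indices
$r_j$ such that
\[
U_j=\langle e_{j,1},\dots,e_{j,r_j}\rangle,\qquad
\lambda_{j,r_j+1}\ge\lambda_{j,r_j}+\eps .
\]
Also $|\lambda_{j,l}|\le C$, and $\sum_l\lambda_{j,l}=0$ by Minkowski's second theorem. For
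$\bl\in\{1,\dots,N\}^s$ put $\lambda(\bl)=\sum_j\lambda_{j,l_j}$, $b_\bl=\bigotimes_jb_{j,l_j}$ and
$e_\bl=\bigotimes_je_{j,l_j}$.

\smallskip\emph{Step 1: a subspace which does not depend on $x$.}
Let $W=(K^m)^{\otimes s}$, the tensor product being over $\Q$. The elements of $K^{\otimes s}$ act
on $W$, and they are functions on the words of length $s$ in the $n$ embeddings. Let
$\pi\in K^{\otimes s}$ be the indicator function of the words in which every embedding occurs $s/n$
times. It acts on $W_\R$ as an orthogonal projection, and
\begin{equation}\label{eq:rank}
\dim\pi W\ge N^s/(s+1)^n .
\end{equation}
For $t$ in $K$, or in any scalar extension of $K$, we have $\pi t^{\otimes s}=\Nm(t)^{s/n}\pi$.

Consider the lattices
\[
\Lambda=\bigotimes_jg(x+h_j)^{\oplus m},\qquad\Lambda_0=\bigotimes_jgh_j^{\oplus m}.
\]
They satisfy $\Lambda=a_x^{\otimes s}\fa_x^{\otimes s}\Lambda_0$. Since $\fa_x$ is principal at each
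rational prime,
\[
\pi\Lambda=(\Nm a_x\Nm\fa_x)^{s/n}\,\pi\Lambda_0=\pi\Lambda_0 .
\]
Put $w=s^{3/4}$ and $\iota=\bigotimes_jga_{h_j}$. Let $S\subset\pi W$ be such that $\iota S$ is the
$\Q$-span of the vectors of length at most $D^{-w}$ in $\pi\Lambda_0$. It is $M$-definable and is
spanned by vectors of height $O(\log D)$. So its span $S_\Omega$ in $V^{\otimes s}$ is defined over
$\F_M$. The vector $v_\bl=a_x^{\otimes s}\iota b_\bl\in\Lambda$ has length $D^{\lambda(\bl)+o(1)}$,
and $\pi v_\bl$ is a nonzero rational multiple of $\iota\pi b_\bl$. Therefore
\begin{equation}\label{eq:short}
\lambda(\bl)<-w\quad\Longrightarrow\quad\pi e_\bl=\Nm(u)^{s/n}\pi b_\bl\in S_\Omega .
\end{equation}

\emph{Step 2: the subspace is small.}
Let $H_\sigma$ be the function which counts the occurrences of $\sigma$ in a word. By Cramer's
rule, $D$ times a primitive idempotent of $K\otimes\overline\Q$ lies in
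$\cO_K\otimes\overline\Z$. Hence $DH_\sigma\in\cO_K^{\otimes s}\otimes\overline\Z$. For an integer
$R\le s$ put
\[
\pi_R=\prod_\sigma\ \prod_{0<|i|\le R}\Bigl(1-\frac{H_\sigma-s/n}{i}\Bigr).
\]
This element is Galois invariant, so $(R!\,D^R)^{2n}\pi_R$ lies in $\cO_K^{\otimes s}$ and preserves
$\Lambda$. It agrees with $\pi$ on the words with $|H_\sigma-s/n|\le R$ for all $\sigma$. In
particular $\pi_s=\pi$.

Take $R=\lfloor s^{2/3}\rfloor$. By Hoeffding's inequality, the rank of $\pi-\pi_R$ on $W$ and the
number of $\bl$ with $\lambda(\bl)<-R$ are both at most
\[
\nu=\lceil CN^s\exp(-c_0s^{1/3})\rceil .
\]
Let $p=\dim S$. Choose $z_1,\dots,z_p\in\Lambda$ such that the $\pi z_i$ are independent and have
length at most $D^{-w}$, and put $\omega=\bigwedge\pi z_i$. Expand $\omega$ using
$\pi=\pi_R+(\pi-\pi_R)$. The terms with more than $\nu$ factors $(\pi-\pi_R)z_i$ vanish. So there is
a positive integer of size $O(D^{2nRp+2ns\nu})$ whose product with $\omega$ lies in
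$\bigwedge^p\Lambda$.

By Minkowski's second theorem, the $v_\bl$ span a sublattice of index $O(1)$ in $\Lambda$, and after
normalization they are the image of an orthonormal basis under a map which is $O(1)$ together with
its inverse. A nonzero vector of $\bigwedge^p\Lambda$ is thus, up to a bounded factor, at least as
long as the product of the $p$ smallest lengths $|v_\bl|$. This product is at least
$D^{-Rp-Cs\nu-o(1)}$. Since $|\omega|\le D^{-wp}$, we obtain $wp\le(2n+1)Rp+Cs\nu$. For large $s$
this gives
\begin{equation}\label{eq:small}
\dim S\le Cs\nu .
\end{equation}

\emph{Step 3: the subspace is large.}
For $0\le j\le s$ and real $t$, let $Z_j(t)\subset V^{\otimes(s-j)}$ be the smallest subspace
defined over $k_j$ which contains all $e_{j+1,l_{j+1}}\otimes\dots\otimes e_{s,l_s}$ with
$\sum_{i>j}\lambda_{i,l_i}<t$. Thus $Z_s(t)$ is $\Omega$ for $t>0$, and is zero otherwise. The space
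of $z$ with $e_{j,l}\otimes z\in Z_{j-1}(t)$ is defined over $k_j$, so
\[
e_{j,l}\otimes Z_j(t-\lambda_{j,l})\subset Z_{j-1}(t)\qquad(1\le l\le N).
\]

The space $U_j$ is not defined over the algebraically closed field $k_{j-1}$ of characteristic zero.
Hence some derivation $\partial$ of $\Omega$ over $k_{j-1}$, acting on coordinates, does not
preserve it. Choose $a\le r_j<b$ such that $e_{j,b}$ occurs in the expansion of $\partial e_{j,a}$.
The space $Z_{j-1}(t)$ is $\partial$-stable, so it contains
\[
\partial e_{j,a}\otimes z+e_{j,a}\otimes\partial z\qquad\text{for all }z\in Z_j(t-\lambda_{j,a}).
\]
The second term vanishes modulo $U_j\otimes V^{\otimes(s-j)}$. Moreover, $\partial e_{j,a}$ and the
$e_{j,l}$ with $l>r_j$, $l\ne b$, form a basis of $V/U_j$. Counting dimensions in
$U_j\otimes V^{\otimes(s-j)}$ and in the quotient, we get
\[
\dim Z_{j-1}(t)\ge\sum_l\dim Z_j(t-\lambda'_{j,l}),
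\]
where $\lambda'_{j,b}=\lambda_{j,a}$, and $\lambda'_{j,l}=\lambda_{j,l}$ for $l\ne b$.

By induction, $\dim Z_0(-w)$ is at least the number of $\bl$ with $\sum_j\lambda'_{j,l_j}<-w$. The
gap gives $\sum_l\lambda'_{j,l}\le-\eps$ for every $j$. By Hoeffding's inequality, $Z_0(-w)$ has
codimension at most $N^se^{-c_0s}$. Since $\pi^{-1}(S_\Omega)$ is defined over $k_0$,
\eqref{eq:short} gives $\pi Z_0(-w)\subset S_\Omega$. Hence
\[
\dim S\ge\dim\pi W-N^se^{-c_0s}.
\]
For large $s$ this contradicts \eqref{eq:rank} and \eqref{eq:small}.
\end{proof}

\subsection{Construction of the group}\label{sec:group}
Call $(x,u)$ \emph{freely framed} if $u$ is generic in $T$ over $\F$. The transcendence degree of
$E((x,u)/M)$ over $\F_M$ then depends only on the type of $x$ over $M$. Indeed, an algebraic
dependence among the generators amounts to finitely many polynomial equations between $M$-definable
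functions of $x$ and a tuple $z$ from $\F_M$. If $x'$ has the type of $x$, saturation gives $z'$
such that $(x',z')$ has the type of $(x,z)$, and $z'$ is again a tuple from $\F_M$.

By Proposition~\ref{prop:trdeg} we may choose a base $M$, and $x\in\cA$ with $\delta(x/M)=\rho$, for
which this transcendence degree is as large as possible. Call it $d$.

\begin{lemma}\label{lem:translate}
Let $\tilde y=(y,u)$ be freely framed, where $y$ has the type of $x$ over $M$. Let $(h,t)$ be a
framed point with $h\in\cA-\cA$ and $\delta(y/Mh)=\rho$. Then
\[
E(\tilde y+(h,t)/M)\subset\acl(E(\tilde y/M),\F_{Mh},t).
\]
\end{lemma}
\begin{proof}
We may assume $t=1$. By \eqref{eq:coarse} and Lemma~\ref{lem:indep}, $E(\tilde y/M)$ is independent
of $\F_{Mh}$ over $\F_M$. So $\acl(E(\tilde y/M),\F_{Mh})$ has transcendence degree $d$ over
$\F_{Mh}$. It is contained in $E(\tilde y/Mh)$, and by the maximality of $d$ the two fields are
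equal. By \eqref{eq:transl}, $E(\tilde y/Mh)$ contains $E(\tilde y+(h,1)/M)$.
\end{proof}

Apply Lemma~\ref{lem:cubes}(2) to $x\in\cA$ to get a cube $x_0,h_1,h_2,h_3$. Let $t_1,t_2,t_3$ be
independent generic points of $T$ over $\F$. For nonempty $I\subset\{1,2,3\}$ put
\[
(h_I,t_I)=\sum_{i\in I}(h_i,t_i),\qquad\tilde x_I=(x_I,u_I)=(x_0,1)+(h_I,t_I).
\]
Both $t_I$ and $u_I$ lie in $T(\F)\prod_{i\in I}t_i$. Put
\[
M'=Mx_0,\quad k=\F_{M'},\quad L_I=\acl(k,E(\tilde x_I/M)),\quad\Phi_I=\acl(k,\F_{Mh_I},t_I).
\]
We check the hypotheses of Theorem~\ref{thm:config}.

Every integer combination of $x_0,h_1,h_2,h_3$ has dimension at most $\rho$, and the four have joint
dimension $4\rho$. So combinations whose coefficient vectors extend to a basis of $\Z^4$ are
$\delta$-independent, each of dimension $\rho$. With Lemma~\ref{lem:indep} and \eqref{eq:coarse},
this shows that over $k$:
\begin{itemize}
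\item each $L_I$ has transcendence degree $d$, and any two of them are independent;
\item $L_1,L_2,L_3$ are independent;
\item $\Phi_I$ and $\Phi_{I'}$ are independent for disjoint $I,I'$.
\end{itemize}
Lemma~\ref{lem:translate}, applied to $\tilde x_I=(x_0,t_I)+(h_I,1)$, gives $L_I\subset\Phi_I$. For
disjoint $I,I'$ it also gives
\[
L_{I\cup I'}\subset\acl(L_I,\Phi_{I'})\cap\acl(\Phi_I,L_{I'})=\acl(L_I,L_{I'}),
\]
where the equality follows from the independence of $\Phi_I$ and $\Phi_{I'}$. The fields
$L_I,L_{I'},L_{I\cup I'}$ thus have joint transcendence degree $2d$, and each is algebraic over the
other two. Theorem~\ref{thm:config} now provides a group $G$ of dimension $d$ over $k$, and generic
points $\xi_1,\xi_2$.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:end}
Write $\tilde y_i=(y_i,u_i)$, $i=1,2,3$, for $\tilde x_{\{1\}},\tilde x_{\{2\}},\tilde x_{\{1,2\}}$.
Put $E_i=E(\tilde y_i/M)$, $\fa_i=\fa_{y_i}$, $\fa_0=\fa_{x_0}$ and $\xi_3=\xi_1+\xi_2$. The $y_i$
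are pairwise $\delta$-independent of dimension $\rho$ over $M'$. From
$\tilde y_1+\tilde y_2=\tilde y_3+(x_0,1)$ we get
\begin{equation}\label{eq:gamma}
u_1u_2=\gamma u_3,\qquad\gamma=\frac{a_{y_1}a_{y_2}}{a_{y_3}a_{x_0}}\in K^\times,\qquad
(\gamma)=\frac{\fa_3\fa_0}{\fa_1\fa_2}.
\end{equation}

By \eqref{eq:stab} and \eqref{eq:coarse}, $\acl(\F,\xi_i)=\acl(\F,u_i)$. Let $C_1,C_2,C_3$ be the
loci over $\F$ of $(\xi_1,u_1)$, $(\xi_2,u_2)$, $(\xi_3,u_1u_2)$ in $G\times T$. They are
irreducible of dimension $n-1$. The first two points are independent over $\F$, so
$C_1+C_2\subset C_3$. It follows that $C_3$ is a translate of $C_1$ and of $C_2$, and that its
stabilizer contains $C_2-C_2$. Hence all three are cosets of one connected subgroup
$J\subset G\times T$. The projection $J\to T$ is an isogeny, so $J$ is a torus. The projection
$J\to G$ has finite kernel.

Let $\Psi$ be a homomorphism of algebraic groups on $G\times T$, defined over $k$ and trivial on
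$J$. Then $\Psi(\xi_i,u_i)$ is defined over $\F$, and by \eqref{eq:coarse} it is also defined over
$\acl(\F_{M'\fa_i},u_i)$. Since $u_i$ is generic over $\F$,
\begin{equation}\label{eq:Psi}
\Psi(\xi_i,u_i)\text{ is defined over }\F_{M'\fa_i}\qquad(i=1,2,3).
\end{equation}
In particular these three points are pairwise $\delta$-independent over $M'$.

\smallskip\emph{Step 1: $G$ is linear.}
Let $B$ be the abelian quotient of $G$ in Chevalley's theorem. The torus $J$ maps trivially to $B$.
By \eqref{eq:Psi} and Lemma~\ref{lem:abelian}, the image of $\xi_1$ lies in $B(k)$. It is also
generic, so $B=0$. Thus $G$ is the product of a torus and a vector group. Being a subtorus of
$G\times T$, the group $J$ is defined over $k$.

\smallskip\emph{Step 2: a multiple of $y_1$ is localized.}
Since $J\to G$ has finite kernel, there are a standard $\ell\ge1$ and a homomorphism $\psi:G\to T$
over $k$ with $\psi(\xi)=u^\ell$ for $(\xi,u)\in J$. The points $f_i=\psi(\xi_i)u_i^{-\ell}$ satisfy
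\eqref{eq:Psi}, and $f_1f_2=f_3\gamma^{-\ell}$.

Write $t^\flat=t^n/\Nm t$, both for points of $T$ and for ideals. Take the norms of the $f_i^\flat$
from $K\otimes K'$ to $K$, where $K'$ is a common Galois field of definition, of standard degree
$e$. We obtain $\beta_i\in K^\times$ of height $O(\log D)$ with
\[
\delta(\beta_i/M'\fa_i)=0,\qquad\beta_1\beta_2=\beta_3(\gamma^\flat)^{-\ell e}.
\]
By \eqref{eq:gamma}, the ideals $\fb_i=\beta_i^{-1}(\fa_i^\flat/\fa_0^\flat)^{\ell e}$ satisfy
$\fb_1\fb_2=\fb_3$. Lemma~\ref{lem:ideals} gives $\delta(\fb_1/M')=0$. With $q=n\ell e$, the point
\[
qy_1=a_{y_1}^q(\Nm\fa_1)^{\ell e}\beta_1\cdot\fb_1(\fa_0^\flat)^{\ell e}
\]
is therefore localized over $M'$. The next two steps remove the factor $q$.

\smallskip\emph{Step 3: $d=n-1$.}
Let $G'$ be the quotient of $G$ by the image of $J$, and let $\phi_i\in G'$ be the image of $\xi_i$.
By \eqref{eq:Psi}, $\delta(\phi_i/M'\fa_i)=0$. Add the parameters of $G'$ to $M'$, and apply
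Lemma~\ref{lem:cubes}(1) to the points $(y_i-x_0,\phi_i)$ of $\cP\times G'$. In the resulting set
$Y$ choose
\[
a=(y-x_0,\phi),\qquad a'=(y'-x_0,\phi')
\]
of joint dimension $2\rho$ over $M''=M'Y$. Put $b=a'+qa$, so that $\delta(b/M'')\le\rho$.

The point $b$ determines $y'+qy$, and $qy$ is localized by Step 2. So $y'$ is localized over
$M''b$. By Lemma~\ref{lem:loc}, $\fa_{y'}$ has dimension zero over $M''b$. The same then holds for
$\phi'$, hence for $q\phi$, and hence for $\phi$, because multiplication by $q$ on $G'$ has finite
fibres. Therefore
\[
\rho\ge\delta(b/M'')\ge\delta(\phi/M'')+\delta(b/M''a)=\delta(\phi/M'')+\rho .
\]
As $\delta(a/M'')=\delta(a/M')$, this gives $\delta(\phi/M')=0$, that is, $\phi_1\in G'(k)$. But
$\phi_1$ is generic. So $G'$ is trivial, and $d=\dim J=n-1$.

\smallskip\emph{Step 4: $y_1$ is localized.}
The spaces $U_{y_i}$ have the same set of nonzero Pl\"ucker coordinates. By \eqref{eq:stab}, the
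ratios of these coordinates transform by characters which generate the character group of $T$. So
there is a monomial map $\tau$, from subspaces with this set of nonzero coordinates to $T$, such
that $\tau(tU)=t\tau(U)$. Put $\tau_i=\tau(U_{y_i})$ and $v_i=u_i\tau_i=\tau(U(\tilde y_i))$.

The point $v_i\in T(E_i)$ is generic over $\F$, so $E_i=\acl(\F_M,v_i)$ by Step 3. This has two
consequences. The space
\[
U'=\tau_1^{-1}U_{y_1}=v_1^{-1}U(\tilde y_1)
\]
is defined over $E_1\cap\F=\F_M$. The point $\gamma\tau_1\tau_2/\tau_3=v_1v_2/v_3$ is defined over
$\acl(k,v_1,v_2)\cap\F=k$.

For a ratio $\chi=\sigma/\sigma'$ of two embeddings, consider the ideals
$\fn_{i,\chi}=\chi(\tau_i)/\chi(\fa_i)$ in the Galois closure of $K$. By \eqref{eq:gamma},
\[
\fn_{1,\chi}\fn_{2,\chi}=\fn_{3,\chi}\cdot\chi(\gamma\tau_1\tau_2/\tau_3)/\chi(\fa_0).
\]
The last factor has dimension zero over $M'$. So $\delta(\fn_{1,\chi}/M')=0$ by
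Lemma~\ref{lem:ideals}.

Add $U'$ and all $\fn_{1,\chi}$ to $M'$. Let $y'$ have the type of $y_1$ and be
$\delta$-independent of $y_1$ over $M'$. Then $t=\tau(U_{y'})/\tau_1$ carries $U_{y_1}$ to $U_{y'}$.
Both spaces are rational, so $t$ is Galois invariant by \eqref{eq:stab}. It is thus represented by
some $\alpha\in K^\times$ of height $O(\log D)$. The equality of the ideals $\fn_\chi$ for $y_1$ and
$y'$ says that all conjugates of $\fd=\alpha\fa_1/\fa_{y'}$ coincide. Hence $\fd^n=(\Nm\fd)$, and
so $\fd=r\fd_0$ with $r$ rational and $\fd_0$ an integral divisor of $D\cO_K$. There are $D^{o(1)}$
such divisors. Therefore
\[
y_1=(a_{y_1}r/\alpha)\cdot\fd_0\fa_{y'}
\]
is localized over $M'y'$. Since $\delta(y_1/M'y')=\rho$, this contradicts Lemma~\ref{lem:loc} and
proves Theorem~\ref{thm:main}.\qed

\subsection{The cusp and the tubes}\label{sec:cor}
We return to standard number fields. Tubes in $K_\R$ are defined as before, with
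$a\in K_\R^\times$ and $e^{-1}\le|\sigma a|\le e$. We measure volumes in $\cP$ using the norm one
elements of $K_\R^\times$. The identity component has volume $\asymp R_K$, and the whole group has
volume at most $D^{1/2+o(1)}$.

\begin{theorem}\label{thm:subgroup}
For every $n\ge2$ and $\eps>0$ there is $\kappa>0$ with the following property. Let $K$ be primitive
of degree $n$ with $D\ge1/\kappa$. Let $\mu$ be the invariant probability measure on a coset of an
open subgroup $H\subset\cP$ of volume at least $D^\eps$. Then the set $\{x:\hgt(L_x)\ge D^\eps\}$
has measure at most $D^{-\kappa}$. So does $\{x:L_x\in\cT(z,D^{-\eps})\}$, for every unimodular
lattice $z\subset K_\R$.
\end{theorem}
\begin{proof}
We may assume that $\eps$ is small in terms of $n$. Put $\eta=\eps/(10n)$.

Let $H'$ be the subgroup of $H$ killed by $D\cdot|\pi_0(\cP)|$. It has at most $D^{2n}$ elements and
meets every component of $H$. The identity component is a flat torus with injectivity radius
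$\gg1$, so its diameter is at most $D^{1/2+o(1)}$. Hence $H'$ is $1$-dense in $H$, and a cell
contains a proportion $O(D^{-\eps})$ of any coset of $H'$.

Let $m\le2$ and $\|g^{\pm1}\|\le D$. If the $(g,\eta)$-unstable points had measure greater than
$D^{-\kappa}$, they would meet some coset of $H'$ in a set $\cA$ with $|\cA|>D^{-\kappa}|H'|$. This
set has at least $|\cA|^4/|H'|>D^{-\kappa}|\cA|^3$ additive quadruples. For small $\kappa$ this
contradicts Theorem~\ref{thm:main}. It remains to show that each set in the statement consists of
$(g,\eta)$-unstable points for a suitable $g$.

For the first set, take $m=1$ and $g=1$. Minkowski's second theorem gives the gap, and a proper
nonzero $\Q$-subspace of a $K$-line is not a $K$-subspace.

For the second set, we may assume $\hgt(z)\le D^\eta$. Otherwise the first assertion, with $\eta/2$
in place of $\eps$, applies to the tube. Now $z$ has a basis of length $O(D^{(n-1)\eta})$. So it
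contains independent vectors $w_1,w_2$ of length at most $D^{n\eta}$ with $|\sigma w_1|\ge1$ for all
$\sigma$. Take $m=2$ and
\[
g(v,v')=\bigl(v,\ D^\eps(v'-vw_2/w_1)\bigr).
\]
Suppose that $L_x=ahz$ lies in the tube, and put $v_i=ahw_i$. Then $|g(v_1,v_2)|\ll D^{\eps/5}$. The
lattice $gL_x^{\oplus2}$ has rank $2n$ and covolume $D^{n\eps}$, so its last minimum is
$\gg D^{\eps/2}$. Hence its minima have a gap of ratio at least $D^\eta$ such that the span below
the gap contains $g(v_1,v_2)$.

Suppose that this span is a $K$-subspace. Its preimage under $g$ is then the graph of multiplication
by $\theta=v_2/v_1\in K\setminus\Q$, and it is spanned by vectors of $L_x^{\oplus2}$ of length
$D^{O(\eps)}$. So the matrix of $\theta$ in a reduced basis of $L_x$ has rational entries with
numerators and denominators at most $D^{O(\eps)}$. Since $\theta$ generates $K$, this gives
$D\le D^{O(\eps)}$, which is false for small $\eps$. Thus $x$ is $(g,\eta)$-unstable.
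\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:orbits} and~\ref{thm:CM}]
Apply Theorem~\ref{thm:subgroup} with $\eps/3$ in place of $\eps$. For Theorem~\ref{thm:orbits}, let
$H$ be the identity component of $\cP$. For Theorem~\ref{thm:CM}, the group $\cP$ is an extension of
the class group by a circle, and we use the preimage of $C$. If a class contains an integral ideal
of norm at most $D^{1/2-\eps}$, its lattices have height $\gg D^{\eps/2}$. The lattices above a ball
of radius $D^{-\eps}$ lie in a tube of radius $O(D^{-\eps})$.
\end{proof}

\begin{thebibliography}{ELMV11}
\bibitem[BB]{BB} M. Bays, E. Breuillard, \emph{Projective geometries arising from Elekes--Szab\'o
problems}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021); arXiv:1806.03422.
\bibitem[BHM]{BHM} M. Bays, M. Hils, R. Moosa, \emph{Model theory of compact complex manifolds with
an automorphism}, Trans. Amer. Math. Soc. 369 (2017); arXiv:1502.06521.
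\bibitem[BGK]{BGK} J. Bourgain, A. Glibichuk, S. Konyagin, \emph{Estimates for the number of sums
and products and for exponential sums in fields of prime order}, J. London Math. Soc. 73 (2006).
\bibitem[Br]{Br} N. Broberg, \emph{A note on a paper by R. Heath-Brown: ``The density of rational
points on curves and surfaces''}, J. Reine Angew. Math. 571 (2004).
\bibitem[DGL1]{DGL1} N.-T. Dang, N. Gargava, J. Li, \emph{Density of shapes of periodic tori in the
cubic case}, arXiv:2502.12754.
\bibitem[DGL2]{DGL2} N.-T. Dang, N. Gargava, J. Li, \emph{Density of shapes of periodic tori in
arbitrary rank}, arXiv:2611.39831.
\bibitem[DS]{DS} O. David, U. Shapira, \emph{Shapes of unit lattices and escape of mass},
arXiv:1607.04048.
\bibitem[Du]{Du} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass
forms}, Invent. Math. 92 (1988).
\bibitem[ELMV09]{ELMV} M. Einsiedler, E. Lindenstrauss, Ph. Michel, A. Venkatesh,
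\emph{Distribution of periodic torus orbits on homogeneous spaces}, Duke Math. J. 148 (2009).
\bibitem[ELMV11]{ELMV3} M. Einsiedler, E. Lindenstrauss, Ph. Michel, A. Venkatesh,
\emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. 173
(2011).
\bibitem[ELV]{ELV} J. Ellenberg, B. Lawrence, A. Venkatesh, \emph{Sparsity of integral points on
moduli spaces of varieties}, arXiv:2109.01043.
\bibitem[FW]{FW} G. Faltings, G. W\"ustholz, \emph{Diophantine approximations on projective spaces},
Invent. Math. 116 (1994).
\bibitem[HM]{HM} G. Harcos, Ph. Michel, \emph{The subconvexity problem for Rankin--Selberg
$L$-functions and equidistribution of Heegner points. II}, Invent. Math. 163 (2006).
\bibitem[Hr]{Hr} E. Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. 54
(2013).
\bibitem[HY]{HY} P. Humphries, L. Yang, \emph{Rankin--Selberg subconvexity via spectral
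reciprocity}, arXiv:2606.11451.
\bibitem[MV]{MV} Ph. Michel, A. Venkatesh, \emph{Equidistribution, $L$-functions and ergodic theory:
on some problems of Yu. Linnik}, Proc. ICM Madrid (2006).
\bibitem[OAI]{OAI} OpenAI, \emph{Equidistribution of prime-degree torus packets with arbitrary local
type}, preprint (2026), github.com/openai/math.
\bibitem[Sh]{Sh} U. Shapira, \emph{Full escape of mass for the diagonal group}, Int. Math. Res. Not.
(2017).
\bibitem[Si]{Si} J. Silverman, \emph{Heights and the specialization map for families of abelian
varieties}, J. Reine Angew. Math. 342 (1983).
\bibitem[SY]{SY} O. Solan, Y. Yifrach, \emph{Tori approximation of families of diagonally invariant
measures}, Geom. Funct. Anal. 33 (2023).
\bibitem[TV]{TV} T. Tao, V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.
\end{thebibliography}
\end{document}
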